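\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Dc}{\mathbf D_{\mathrm{cris}}}
\newcommand{\Drig}{\mathbf D^{\dagger}_{\mathrm{rig}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\CR}{\mathcal R}
\newcommand{\CE}{\mathcal E}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CV}{\mathcal V}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\f}{\mathbf f}
\newcommand{\g}{\mathbf g}
\newcommand{\bD}{\mathbf D}
\newcommand{\bF}{\mathbf F}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bW}{\mathbf W}
\newcommand{\BF}{\mathbf{BF}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\Sel}{\mathrm{Sel}}
\newtheorem{theorem}[subsubsection]{Theorem}
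\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}

\begin{document}
\title{The extra-zero formula for $p$-adic Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the derivative formula of Benois' Extra-zero conjecture for the $p$-adic Rankin--Selberg $L$-function of any two newforms of weights at least $2$ and levels prime to $p$, under only the hypotheses with which the conjecture is stated. Benois and Horte treated forms of equal weight under conditions on the slopes and characters which exclude, for example, all pairs of elliptic curves. These conditions are removed here.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

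\subsection{The extra-zero conjecture}
Fix an odd prime $p$ and embeddings of $\overline\Q$ in $\mathbf C$ and $\overline\Q_p$. Let $V$ be the $p$-adic realization, with coefficients in a finite extension $E/\Q_p$, of a motive over $\Q$ of weight $-2$ with good reduction at $p$. The conjecture of Benois \cite{Ben14} is stated under the following conditions.
\begin{itemize}
\item[\bf C1)] $H^0(\Q,V)=H^0(\Q,V^*(1))=0$.
\item[\bf C2)] $\Dc(V)^{\varphi=1}=0$.
\item[\bf C3)] The action of $\varphi$ on $\Dc(V)$ is semisimple at $p^{-1}$.
\item[\bf C4)] $H^1_f(\Q,V^*(1))=0$.
\item[\bf C5)] The map $H^1_f(\Q,V)\to H^1_f(\Q_p,V)$ is injective.
\end{itemize}
A $\varphi$-stable subspace $D\subset\Dc(V)$ is \emph{regular} if the map
\[
D\oplus H^1_f(\Q,V)\to \Dc(V)/\Fil^0\Dc(V),
\]
given on the second summand by the Bloch--Kato logarithm $\log_V$, is bijective. Perrin-Riou's conjectural formula for the value of the $p$-adic $L$-function attached to $D$ contains the factor
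\[
\CE(V,D)=\det(1-p^{-1}\varphi^{-1}\mid D)\,\det(1-\varphi\mid \Dc(V)/D).
\]
This factor vanishes when $e=\dim D^{\varphi=p^{-1}}$ is positive. The Extra-zero conjecture then predicts a zero of order $e$. It also predicts that the leading coefficient is given by Perrin-Riou's formula with $\CE(V,D)$ replaced by $\CL(V,D)\CE^+(V,D)$. Here $\CL(V,D)$ is the invariant of \cite{Ben14}, and $\CE^+(V,D)$ is the product of the non-zero linear factors of $\CE(V,D)$.

\subsection{Rankin--Selberg $L$-functions}
Let $f=\sum a_nq^n$ and $g=\sum b_nq^n$ be cuspidal newforms of weights $k\geqslant l\geqslant2$, levels $N_f,N_g$ prime to $p$, and characters $\ep_f,\ep_g$. Put $N=\mathrm{lcm}(N_f,N_g)$, view $\ep=\ep_f\ep_g$ as a character modulo $N$, and set
\[
L(f,g,s)=L(\ep,2s+2-k-l)\sum_{n\geqslant1}a_nb_nn^{-s}.
\]
Let $W_f$ be Deligne's representation. The eigenvalues of $\varphi$ on $\Dc(W_f)$ are the roots $\alpha(f),\beta(f)$ of the Hecke polynomial at $p$. A Tate twist of $W_f\otimes W_g$ can have weight $-2$ only if $k+l$ is even, and {\bf C1)} fails if $g$ is the conjugate form $f^*$. \emph{We therefore assume throughout that $k+l$ is even and $g\neq f^*$.} Put
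\[
s_0=\tfrac{k+l}2,\qquad m=\tfrac{k-l}2,\qquad V=W_f\otimes W_g(s_0),\qquad D=\Dc(W_f)^{\varphi=\alpha(f)}\otimes\Dc(W_g(s_0)).
\]
The point $s_0$ is critical if $k>l$ and non-critical if $k=l$.

As in \cite{LZ16}, the $p$-stabilization $f_\alpha$ is called \emph{noble} if $\alpha(f)\ne\beta(f)$ and $\Dc(W_f)^{\varphi=\alpha(f)}\neq\Fil^1\Dc(W_f)$. The second condition is automatic when $v_p(\alpha(f))<k-1$.

Suppose that $f_\alpha$ is noble and $\alpha(g)\neq\beta(g)$. Let $\f=\sum\mathbf a_nq^n$ be the Coleman family through $f_\alpha$, over a small closed disc $U$ around $k$ in the weight space $\mathcal W$. At $x=k$ and at all large integers $x\in U$ it specializes to the stabilization of a newform $f_x$, with $\alpha(f_x)=\mathbf a_p(x)$. We call these weights classical. Set
\begin{gather*}
L^\circ(f_x,g,j)=\frac{\Gamma(j)\Gamma(j-l+1)\,L(f_x,g,j)}{(-i)^{x-l}2^{x-1}(2\pi)^{2j-l+1}\langle f_x,f_x\rangle_{\Gamma_1(N_f)}},\qquad
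C(f_x)=\Big(1-\frac{\beta(f_x)}{p\alpha(f_x)}\Big)\Big(1-\frac{\beta(f_x)}{\alpha(f_x)}\Big),\\
\CE(f_x,g,j)=\prod_{\mu\in\{\alpha(g),\beta(g)\}}\Big(1-\frac{p^{j-1}}{\alpha(f_x)\mu}\Big)\Big(1-\frac{\beta(f_x)\mu}{p^j}\Big).
\end{gather*}
At least one stabilization of $g$ is noble. By \cite{Hi,Ur,LZ16,Lo} there is thus a unique analytic function $L_p(\f,g)$ on $U\times\mathcal W$ such that
\begin{equation}\label{interp}
L_p(\f,g)(x,j)=\frac{\CE(f_x,g,j)}{C(f_x)}\,L^\circ(f_x,g,j)\qquad\text{for $x$ classical and }l\leqslant j<x.
\end{equation}
The $p$-adic $L$-function attached to $D$ is $L_{p,\alpha}(f,g,s)=L_p(\f,g)(k,s)$. One has $\CE(V,D)=\CE(f,g,s_0)$. This vanishes exactly when the roots for $g$ can be labelled so that
\begin{equation}\label{exc}
\alpha(f)\beta(g)=p^{s_0-1},
\end{equation}
and then
\[
\CE^+(V,D)=\Big(1-\frac{p^{s_0-1}}{\alpha(f)\alpha(g)}\Big)\Big(1-\frac{\beta(f)\alpha(g)}{p^{s_0}}\Big)\Big(1-\frac{\beta(f)\beta(g)}{p^{s_0}}\Big).
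\]

\subsection{Earlier work}
Let $k=l$. Bertolini--Darmon--Rotger \cite{BDR} and Kings--Loeffler--Zerbes \cite{KLZ20} expressed $L_{p,\alpha}(f,g,k)$ through the $p$-adic regulator of a Beilinson--Flach element. When (\ref{exc}) holds, Benois and Horte \cite{BH} computed the derivative under four assumptions:
\begin{itemize}
\item[\bf M1)] $\alpha(f)\ne\beta(f)$ and $\alpha(g)\neq\beta(g)$;
\item[\bf M2)] $\alpha(f)$ and $\alpha(g)$ have valuation less than $k-1$;
\item[\bf M3)] $\ep_f$, $\ep_g$ and $\ep$ have conductors $N_f$, $N_g$ and $N$;
\item[\bf M4)] $\ep(p)\neq1$.
\end{itemize}
They note that {\bf M3)} can be weakened, but their method needs {\bf M4)}, and in particular $\ep\neq1$. This is a serious restriction. By (\ref{exc}), $\alpha(f)$ is a common root of the Hecke polynomials of $f$ and $g^*$. Unless it lies in the field generated by the coefficients of $f$ and $g$, the two polynomials coincide and {\bf M4)} fails. The case $g=f^*$, where the complex $L$-function has a pole, is of a different nature; see \cite{RR}.

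\subsection{The main results}
For $k=l$ we construct in Section~\ref{sec:units} a Beilinson--Flach element $\xi\in H^1_f(\Q,V)$. We write $R_p$ and $R_\infty$ for its $p$-adic and archimedean regulators (Definition~\ref{def:reg}); the latter is never zero. For $k>l$ we put $R_p=R_\infty=1$. In both cases set
\[
L^+=\frac{\CE^+(V,D)}{C(f)}\cdot\frac{R_p}{R_\infty}\cdot L^\circ(f,g,s_0).
\]

\begin{thmI}
Assume that $V$ satisfies {\bf C1--5)}, that $D$ is regular and that $\CE(V,D)=0$. Then $e=1$, the function $L_{p,\alpha}(f,g,s)$ is defined and vanishes at $s_0$, and
\[
L'_{p,\alpha}(f,g,s_0)=\CL(V,D)\cdot\frac{\CE^+(V,D)}{C(f)}\cdot\frac{R_p}{R_\infty}\cdot L^\circ(f,g,s_0).
\]
\end{thmI}

This is the formula of the conjecture in the normalization (\ref{interp}). There is no assumption on the characters, the slopes or the difference of the weights, and $R_p$ is not assumed to be non-zero.

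The next theorem needs no hypothesis on Selmer groups. Let $\bD\subset\Drig(V)$ be the $(\varphi,\Gamma)$-submodule attached to $D$. Its Tate dual $\bD^*(\chi)$ is a quotient of $\Drig(V^*(1))$. Under (\ref{exc}) the space $H^0(\bD^*(\chi))$ is a line; let $v$ be a basis. Let $\ord$ and $\log\chi$ be the usual basis of $H^1(\Q_p,E)$, recalled in \S\ref{ss:not}.

\begin{thmII}
Assume that $f_\alpha$ and $g_\alpha$ are noble and that {\rm(\ref{exc})} holds. Then $L_{p,\alpha}(f,g,s_0)=0$, and there is a class $Z\in H^1(\Q,V^*(1))$, unramified outside $p$, whose image in $H^1(\bD^*(\chi))$ is
\[
v\cup\big(L'_{p,\alpha}(f,g,s_0)\cdot\ord+L^+\cdot\log\chi\big).
\]
\end{thmII}

Under {\bf M1--4)}, the class $Z$ is proportional to the one used in \cite{BH}, and the ratio of its two coordinates is the ad hoc invariant $\widetilde\CL$ of that paper. Thus Theorem~II extends the main theorem of \cite{BH} by removing {\bf M3)} and {\bf M4)}, weakening {\bf M2)} and allowing $k>l$. It is written with $\xi$ and $L(f,g,k)$, so no epsilon factor appears.

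We do not prove that $\CL(V,D)\neq0$, or that $R_p\neq0$. The prediction that the zero is simple therefore remains open. Nor do we consider regular submodules which do not come from a stabilization of one of the forms.

\subsection{Examples}
1) Let $f$ and $g$ correspond to non-isogenous elliptic curves over $\Q$ with good reduction at $p$ and the same number of points over $\mathbb F_p$. Let $\alpha(f)=\alpha(g)$ be a root of valuation less than $1$. Then Theorem~II applies. Here $\ep=1$.

2) Let $f$ be a form without complex multiplication, with $f_\alpha$ noble. Let $g$ be the newform attached to $f^*\otimes\vartheta$, where $\vartheta\neq1$ is an even Dirichlet character with $\vartheta(p)=1$. Then $V=(E\oplus\mathrm{ad}^0W_f)\otimes\vartheta(1)$. Conditions {\bf C1--3)} are clear, and {\bf C4)} follows from the vanishing of adjoint Selmer groups over totally real fields \cite{NT}. By Poitou--Tate duality $H^1_f(\Q,V)$ is then a line, spanned by a cyclotomic unit. By Brumer's theorem, $\log_V$ maps it to a non-zero scalar endomorphism of $\Dc(W_f)$. This gives {\bf C5)} and the regularity of $D$. So Theorem~I is unconditional for these non-critical motives. None of them satisfies {\bf M4)}.

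\subsection{Outline of the proof}
As in \cite{BH}, the class $Z$ comes from the Beilinson--Flach family of Loeffler and Zerbes \cite{LZ16}. Its two local coordinates are the derivative of $L_{p,\alpha}$ and the value of an improved $p$-adic $L$-function. The local computation behind this is due to Benois \cite{Ben14a} and, in the ordinary case, to Venerucci; see \cite[\S4.4]{LZ19}, where Hida's improved $L$-function is also used. Three further steps are needed.

The first is to evaluate the improved $L$-function when $k=l$. Benois and Horte use a functional equation, which leads to an indeterminate expression when $\ep(p)=1$. We instead compute directly the Frobenius on the extension defined by a modular unit (Theorem~\ref{thm:reg}). This is in the spirit of Besser's formula \cite{Bes}. A similar use of extensions, for diagonal classes and following Sangiovanni Vincentelli and Skinner, is made in \cite{HKM}.

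The second concerns the smoothing factor in the Beilinson--Flach family, which vanishes at $s_0$ when $\ep=1$. The same obstruction is noted in \cite[Remark~2.2.11]{BLV}. Using the tame norm relations, we show that the family itself is divisible by this factor (Theorem~\ref{thm:smooth}).

The third is the case where $g_\alpha$ is not noble, which the conjecture allows but \cite{LZ16} does not cover. We reach it by a limit argument on the eigencurve (Proposition~\ref{prop:limit}).

\subsection{The plan of the paper}
Sections \ref{sec:log} and \ref{sec:tri} contain the local computation and the description of $\CL(V,D)$. Section~\ref{sec:units} constructs $\xi$. The first step above is carried out in Section~\ref{sec:imp}, and the other two in Section~\ref{sec:BF}. Theorems I and II are deduced in Section~\ref{sec:main}.

\section{The large logarithm}\label{sec:log}

\subsection{Notation and conventions}\label{ss:not}
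\subsubsection{}
We enlarge $E$ whenever convenient. Let $\chi:\Gamma=\mathrm{Gal}(\Q_p(\mu_{p^\infty})/\Q_p)\simeq\Z_p^\times$ be the cyclotomic character, and $\gamma$ a topological generator of $\Gamma$. On a small disc of $\mathcal W$ centred at an integer, a letter such as $x$ denotes the coordinate for which the universal character is $\chi^x$.

For an affinoid algebra $A$, let $\CR_A$ be the Robba ring in the variable $X$ and $\CR_A^+$ its subring of power series. Put $t=\log(1+X)$ and $\partial=(1+X)d/dX$. The Amice transform identifies the distribution algebra $\mathcal H_A(\Gamma)$ with $(\CR_A^+)^{\psi=0}$. Under this identification, $\partial$ is multiplication by $\chi$ and the value at $X=0$ is the total mass.

\subsubsection{}
A class in the first cohomology group of a $(\varphi,\Gamma)$-module is represented by a pair $(y_1,y_2)$ with $(\gamma-1)y_1=(\varphi-1)y_2$. Let $\ord\in H^1(\Q_p,E)$ be the unramified homomorphism sending the arithmetic Frobenius to $1$. In $H^1(\Q_p,E)=H^1(\CR_E)$ one has
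\begin{equation}\label{coord}
c_1\,\ord+c_2\log\chi=\mathrm{cl}\big(-c_1,\ c_2\log\chi(\gamma)\big).
\end{equation}
The cohomology of $(\varphi,\Gamma)$-modules and of global Galois representations over affinoid algebras is given by perfect complexes, compatibly with base change \cite{KPX,Po}.

\subsection{Modules of rank one}\label{ss:rk1}
\subsubsection{}
Let $A$ be the algebra of a closed polydisc, and let $a\in A^\times$ be non-constant. Let $J\subset\mathcal W$ be a closed disc around the integer $m\geqslant0$, with coordinate $j$, and put $A_J=A\widehat\otimes\CO(J)$. Let $\bM=\CR_{A_J}\mathbf e$, with $\varphi\mathbf e=a\mathbf e$ and $\gamma\mathbf e=\chi(\gamma)^{-j}\mathbf e$. By \cite[Theorem~4.4.8]{KPX},
\[
H^1(\bM)=\CR_A^{\psi=a}\otimes_{\mathcal H_A(\Gamma)}A_J .
\]
The quotient $\CR_E/\CR_E^+$ is the space of locally analytic functions on $\Z_p$, on which $\psi$ acts by composition with multiplication by $p$. Its non-zero eigenvalues are therefore powers of $p$. Specializing at the points where $a$ is not a power of $p$, we see that $\CR_A^{\psi=a}\subset\CR^+_A$. Hence, for $G\in\CR_A^{\psi=a}$, the series $G-a\varphi(G)$ is the Amice transform of a distribution $\mu_G$. Perrin-Riou's large logarithm is the $A_J$-linear map
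\[
\Log:H^1(\bM)\to A_J,\qquad \Log(G)(j)=\int_\Gamma\chi^j\,d\mu_G .
\]
It commutes with any base change under which $a$ remains non-constant.

\begin{lemma}\label{lem:local}
Let $x_0$ be a point of $A$ with $p^ma(x_0)=1$. Let $\bM_0$ be the fibre of $\bM$ at $(x_0,m)$, and put $v=t^m\mathbf e\in H^0(\bM_0)$. For each $\mathbf y\in H^1(\bM)$ there is a unique $B\in A$ such that
\[
\Log(\mathbf y)|_{j=m}=(1-p^ma)B.
\]
Up to a non-zero constant independent of $\mathbf y$, the image of $\mathbf y$ in $H^1(\bM_0)$ is
\[
v\cup\Big(\frac{\partial\,\Log(\mathbf y)}{\partial j}(x_0,m)\cdot\ord+B(x_0)\cdot\log\chi\Big).
\]
\end{lemma}

\begin{proof}
The first assertion implies that $\Log(\mathbf y)(x_0,m)=0$. So both assertions are stable under $A_J$-linear combinations, and we may take $\mathbf y=G\in\CR_A^{\psi=a}$. Put $G_1=\partial^mG$. Then $G_1-p^ma\varphi(G_1)$ is the transform of $\mu_1=\chi^m\mu_G$. Evaluating at $X=0$ gives the first assertion, with $B=G_1(0)$.

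Now specialize at $x_0$. Cup product with $v$ is an isomorphism $H^1(\CR_E)\to H^1(\bM_0)$ \cite[Proposition~1.5.9]{Ben11}. The map $\partial^m:\bM_0\to\CR_E$ commutes with $\varphi$ and $\Gamma$ and sends $v$ to $m!$. It therefore induces $m!$ times the inverse isomorphism.

Up to a normalizing constant, the image of $G$ in $H^1(\bM_0)$ is $\mathrm{cl}(G'\mathbf e,G\mathbf e)$, where $G'\in\CR_E^{\psi=0}$ is determined by the cocycle condition. Applying $\partial^m$ gives $\mathrm{cl}(G_1',G_1)$, where $(\gamma-1)G_1'$ is the transform of $-\mu_1$. Since $\mu_1$ has mass $0$, the series $G_1'$ lies in $\CR_E^+$, and
\[
G'_1(0)=-\frac1{\log\chi(\gamma)}\cdot\frac{\partial\,\Log(G)}{\partial j}(x_0,m).
\]
Finally $\varphi-1$ is bijective on $X\CR_E^+$, so $\mathrm{cl}(G_1',G_1)=\mathrm{cl}(G_1'(0),G_1(0))$. We conclude by (\ref{coord}).
\end{proof}

\section{Triangulations and the $\CL$-invariant}\label{sec:tri}

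In Sections \ref{sec:tri}--\ref{sec:BF} we assume that $f_\alpha$ is noble, that $\alpha(g)\ne\beta(g)$, and that (\ref{exc}) holds. We write $G_\Sigma$ for the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$.

\subsection{Families}
\subsubsection{}
Let $W_\f$ be the Galois representation of $\f$. The module $\Drig(W_\f)$ has a saturated submodule $F^+\bD_\f$ of rank one, with a $\Gamma$-invariant basis on which $\varphi=\mathbf a_p$. The function $\mathbf a_p$ is not constant, since $\mathbf a_p(x)$ has complex absolute value $p^{(x-1)/2}$ at classical $x$.

Let $T$ be a small closed disc, with coordinate $w$, in the normalization of the cuspidal eigencurve of tame level $N_g$, centred at a point above $g_\alpha$. It carries a non-constant weight $y=y(w)$, an overconvergent eigenform $\g=\sum\mathbf b_nq^n$, and a Galois representation $W_\g$ of determinant $\ep_g\chi^{1-y}$. There is a $\Gamma$-invariant vector $\eta\in\bD_\g=\Drig(W_\g)$, non-zero at every point, with $\varphi\eta=\mathbf b_p\eta$; see \cite[\S6.4]{KPX}.

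We call $w$ \emph{noble} if $\g_w$ is a noble stabilization of a newform $g_w$ of level $N_g$. All points of large integral weight are noble, so noble points accumulate at $0$. Near a noble point, $\g$ is a Coleman family and $\eta$ defines its triangulation.

\subsubsection{}
Let $S\subset\mathcal W$ be a small closed disc around $s_0$, with coordinate $s$. Put
\[
\CX=U\times T\times S,\qquad \CX_w=U\times\{w\}\times S,\qquad o=(k,0,s_0).
\]
We always take $T$ so small that $y-l$ is bounded by the radius of $S$. Then $j=s-y$ can replace $s$ as a coordinate on $\CX$. Over $\CX$ consider
\[
\bW=W_\f^*\otimes W_\g^*(\chi^{1-s}),\qquad \bN=(F^+\bD_\f\otimes\bD_\g)^*(\chi^{1-s}).
\]
Then $\bN$ is a quotient of $\Drig(\bW)$, and the fibres at $o$ are $\bW_o=V^*(1)$ and $\bN_o=\bD^*(\chi)$. Dualizing the exterior product with $\eta$ and the inclusion of $\CR\eta$, we obtain a complex
\begin{equation}\label{cx}
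\bN'\to\bN\to\bN''
\end{equation}
with $\bN'$ and $\bN''$ of rank one. The module $\bN'$ is the module $\bM$ of \S\ref{ss:rk1} for $j=s-y$ and $a=\mathbf b_p/(\ep_g(p)\mathbf a_p)$. On $\CX_0$ we have
\begin{equation}\label{pma}
p^ma=\frac{p^{s_0-1}}{\mathbf a_p(x)\beta(g)},
\end{equation}
which equals $1$ at $x=k$. We may thus take for the basis $v$ of $H^0(\bN_o)$ the image of the vector $v$ of Lemma~\ref{lem:local}.

\begin{lemma}\label{lem:cx}
After shrinking $\CX$, the following statements hold.

{\rm i)} $\mathbf R\Gamma(G_\Sigma,\bW)$ is represented by a complex $C^1\to C^2$ of finite free modules in degrees $1$ and $2$.

{\rm ii)} $\mathbf R\Gamma(\bN'')$ is represented by a free module of rank one in degree $1$.

{\rm iii)} The complex {\rm(\ref{cx})} induces a distinguished triangle on cohomology.
\end{lemma}

\begin{proof}
By perfectness it suffices to check each statement at $o$. For i), we have $H^0(\Q,V^*(1))=0$ because $g\neq f^*$. For ii), $\Gamma$ acts on a basis of $\bN''_o$ by $\chi^{1-s_0}$, and its crystalline Frobenius is $\beta(g)/\alpha(g)\neq1$. So its $H^0$ and $H^2$ vanish.

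If $g_\alpha$ is noble, (\ref{cx}) is a short exact sequence at $o$. Otherwise $\eta$ is $t^{l-1}$ times a generator of a saturated submodule. The homology of (\ref{cx}) at $o$ is then filtered by modules $\CR_E(\delta)/t$ with $\delta|_\Gamma=\chi^i$ and $1-s_0\leqslant i\leqslant-m-1$. Since $i\neq0$, these modules have no cohomology. This proves iii).
\end{proof}

\subsubsection{}
Let $\CZ$ be either $\CX_w$ or $U\times T'\times S$ for a subdisc $T'\subset T$. Put
\[
\Sel(\CZ)=\ker\big(H^1(G_\Sigma,\bW_\CZ)\to H^1(\bN''_\CZ)\big).
\]
By the lemma, $H^1(\bN'_\CZ)$ is the kernel of $H^1(\bN_\CZ)\to H^1(\bN''_\CZ)$. Localization at $p$ therefore gives a map $\Log:\Sel(\CZ)\to\CO(\CZ)$.

\subsection{The $\CL$-invariant}
\subsubsection{}\label{sss:WM}
Let $\ell\ne p$ be a prime. Over a finite extension of $\Q_\ell$, the representation $W_f$ is either unramified of weight $k-1$, or has weights $k$ and $k-2$ and non-zero monodromy. The analogous statement holds for $W_g$. Hence $H^0(\Q_\ell,V)=0$, and so $H^1_f(\Q_\ell,V)=0$. By duality, every class in $H^1(G_\Sigma,V^*(1))$ is unramified outside $p$.

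\begin{proposition}\label{prop:Linv}
Assume that $V$ satisfies {\bf C1--5)} and that $D$ is regular.

{\rm i)} The map $H^1(G_\Sigma,V^*(1))\to H^1(\bN_o)/E(v\cup\ord)$ is bijective.

{\rm ii)} If a class in $H^1(G_\Sigma,V^*(1))$ has image $v\cup(c_1\ord+c_2\log\chi)$ in $H^1(\bN_o)$, then $c_1=\CL(V,D)c_2$.

{\rm iii)} $H^2(G_\Sigma,V^*(1))=0$.
\end{proposition}

\begin{proof}
The line spanned by $v\cup\ord$ is $H^1_f(\bN_o)$. So i) and ii) are the dual description of the $\CL$-invariant in \cite[\S2.3]{BH}; the map in i) is called $\kappa_{D^\perp}$ there. By {\bf C5)}, no non-zero class in $H^1(G_\Sigma,V)$ is locally trivial at all primes dividing $Np$. Also $H^0(\Q_\ell,V)=0$ for all $\ell$, including $\ell=p$. Poitou--Tate duality now gives iii).
\end{proof}

\section{Modular units and Beilinson--Flach elements}\label{sec:units}

\subsection{Eisenstein series}
\subsubsection{}
The character $\ep$ is even. Put $\hat\ep(d)=\sum_{b\bmod N}\ep(b)\exp(2\pi ibd/N)$. We define a level $M$, a cusp form $h$ and a function $\ep^\flat$ as follows.
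\begin{itemize}
\item If $\ep\neq1$, put $M=N$, $h=g$ and $\ep^\flat=\hat\ep$.
\item If $\ep=1$, choose a prime $c\nmid6Np$ with $a_c\neq c^m\overline b_c$. This is possible because $W_f\not\simeq W_{g^*}(-m)$. Put $M=Nc$, $h(\tau)=g(c\tau)$ and $\ep^\flat(d)=\hat\ep(d)-\hat\ep(d/c)$, where the last term is $0$ if $c\nmid d$.
\end{itemize}
In both cases $M\geqslant5$ and $\ep^\flat(pd)=\ep(p)^{-1}\ep^\flat(d)$.

\subsubsection{}\label{sss:unit}
Let $Y$ be the model of $Y_1(M)$ classifying elliptic curves with an embedding of $\mu_M$. Its cusp $\infty$ is rational. For $0<b<N$ consider the Siegel unit
\[
u_b=q^{NB_2(b/N)/2}\prod_{d\geqslant1,\ d\equiv b\,(N)}(1-q^d)\prod_{d\geqslant1,\ d\equiv-b\,(N)}(1-q^d).
\]
Define $u\in\CO(Y)^\times\otimes\overline\Q$ by
\[
u=\prod_bu_b^{-\hat\ep(b)/2}\quad\text{if }\ep\neq1,\qquad
u=\prod_{d\mid N}\Big(\frac{\Delta(cd\tau)}{\Delta(d\tau)}\Big)^{d\mu(N/d)/24}\quad\text{if }\ep=1 .
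\]
In both cases $u$ is a power of $q$ times $\prod_d(1-q^d)^{-\ep^\flat(d)}$.

For $b'$ prime to $N$, the quotient $u_{b'b}/u_b$ is a unit over $\Z$, that is, a unit in the integral closure of $\Z[j]$ \cite[Chapter~2, \S2]{KL}. If $\ep\neq1$, the exponents $\hat\ep(b)$ sum to zero over each orbit of $(\Z/N\Z)^\times$. So $u$ is then a product of powers of units over $\Z$. If $\ep=1$, the same holds over $\Z[1/c]$, because $\Delta(c\tau)/\Delta(\tau)$ is a unit over that ring.

\subsubsection{}
Extending $\log|\cdot|$ linearly in the exponents, put
\[
F_0=\log|u|^2,\qquad F_r=\sum_{d,\nu\geqslant1}\ep^\flat(d)\nu^{r-1}q^{d\nu}\quad(r\geqslant4\text{ even}).
\]
Let $\delta$ be the Maass--Shimura operator, normalized so that its holomorphic part is $\theta=q\,d/dq$. For classical $x$ put $\pr_x(G)=\langle f_x^*,G\rangle/\langle f_x^*,f_x^*\rangle$. Here the two Petersson products are taken on the same group and are linear in the second variable.

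\begin{proposition}\label{prop:rankin}
Let $x=l+r+2n$ be classical, where $n\geqslant0$ and either $r=0$ or $r\geqslant4$. Then
\[
\pr_x(h\,\delta^nF_r)=\kappa_n(x)\,L^\circ(f_x,g,l+n).
\]
Here, with $\iota$ the ratio of the covolumes of $\Gamma_1(N_f)$ and $\Gamma_0(N)$,
\[
\kappa_n(x)=\iota N^{2-r}\quad\text{if }\ep\ne1,\qquad
\kappa_n(x)=\iota N^{2-r}\,\frac{c^{1-l}\overline b_c-c^{n+1-x}\mathbf a_c(x)}{c+1}\quad\text{if }\ep=1 .
\]
\end{proposition}

\begin{proof}
For even $R\geqslant0$ consider the continuation in $z$ of
\[
\mathrm E_R(\tau,z)=\sum_{(\nu_1,\nu_2)\neq(0,0)}\frac{\ep(\nu_2)\,(\mathrm{Im}\,\tau)^z}{(N\nu_1\tau+\nu_2)^R\,|N\nu_1\tau+\nu_2|^{2z}} .
\]
One has $\delta\mathrm E_R(\tau,z)=-\frac{z+R}{4\pi}\mathrm E_{R+2}(\tau,z-1)$, and Rankin's unfolding gives
\[
\langle f_x^*,g\,\mathrm E_{x-l}(\cdot,z)\rangle_{\Gamma_0(N)}=2(4\pi)^{-s}\Gamma(s)L(f_x,g,s),\qquad s=z+x-1.
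\]
Together these give
\begin{equation}\label{rankin}
\pr_x\big(g\,\delta^n\mathrm E_r(\cdot,z)\big)\big|_{z=1-r}=2\pi(-2i)^r\iota\,L^\circ(f_x,g,l+n).
\end{equation}
Put $\mathrm E^\flat_r=\mathrm E_r$ if $\ep\neq1$, and $\mathrm E_r^\flat(\tau,z)=\mathrm E_r(\tau,z)-\mathrm E_r(c\tau,z)$ if $\ep=1$. Poisson summation in $\nu_2$ gives
\[
\mathrm E_r^\flat(\tau,1-r)=2\pi(-2i)^rN^{r-2}F_r .
\]
For $r=0$ this is Kronecker's limit formula, and it holds up to an additive constant. The constant does not matter: it is killed by $\delta$, and $\pr_x(h)=0$ when $x=l$. This proves the proposition for $\ep\neq1$.

Let $\ep=1$. If $G$ has level $N$ and weight $R$, the average of $G(c\tau)$ over $(\Gamma_1(N)\cap\Gamma_0(c))\backslash\Gamma_1(N)$ is $c^{1-R}(c+1)^{-1}\langle c\rangle^{-1}T_cG$. With $G=\delta^n\mathrm E_r$ we have
\[
h\,\delta^n\mathrm E_r^\flat=g(c\tau)G(\tau)-c^n(gG)(c\tau).
\]
Averaging the two terms shows that
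\[
\pr_x(h\,\delta^n\mathrm E_r^\flat)=\frac{c^{1-l}\overline b_c-c^{n+1-x}\mathbf a_c(x)}{c+1}\,\pr_x(gG),
\]
and we conclude by (\ref{rankin}).
\end{proof}

The expression $\kappa_{s-l}(x)$ is analytic in $(x,s)$, and it is non-zero at $(k,s_0)$ by the choice of $c$. We shrink $U$ and $S$ so that it is a unit on $U\times S$.

\subsection{The element $\xi$}
In the rest of this section $k=l$.

\subsubsection{}
Let $\CV$ be the $(k-2)$nd symmetric power of the relative $H^1$ of the universal elliptic curve over $Y$, with coefficients in $E$. Write $H(\CV)=H^1(Y_{\overline\Q},\CV)$, and let $[G]$ denote the de Rham class of a form $G$ of weight $k$.

With our model of $Y$, the Hecke eigenspace of $H(\CV)$ attached to a newform is a sum of copies of the representation of the \emph{conjugate} form. (This is the Eichler--Shimura relation; compare (\ref{frob}) below.) So $h$ determines a subrepresentation $W_{g^*}\subset H(\CV)$, whose $\Fil^{k-1}$ is spanned by $[h]$. Likewise the trace to level $N_f$, followed by projection to the eigenspace of $f^*$, determines a quotient $H(\CV)\to W_f$, whose $\Fil^{k-1}$ is spanned by $[f^*]$.

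The Kummer class of $u$ is an extension of lisse sheaves $0\to E(1)\to\CK\to E\to0$. It gives an exact sequence
\[
H^0(Y_{\overline\Q},\CV)\to H(\CV)(1)\to H(\CV\otimes\CK)\to H(\CV)\to0 .
\]
The first term maps to zero in $W_f(1)$. By pull-back and push-out we obtain an extension
\[
0\to W_f(1)\to W_u\to W_{g^*}\to0 .
\]
Since $V=\mathrm{Hom}(W_{g^*},W_f)(1)$, this extension defines a class $\xi\in H^1(\Q,V)$. It is Beilinson's construction \cite{Bei}, \cite{KLZ20}, applied to the unit $u$.

\subsubsection{}\label{sss:faltings}
The sheaves $\CV$ and $\CK$ are crystalline on the smooth model of $Y$ over $\Z_p$. By Faltings' comparison theorem \cite[\S V]{Fa}, \cite{Ol}, the representation $H(\CV\otimes\CK)$ is crystalline. Its filtered $\varphi$-module is the logarithmic de Rham cohomology of the associated filtered $F$-isocrystal. In particular $\xi$ is crystalline at $p$, and $\log_V(\xi)$ is the difference between a filtered section and the unique $\varphi$-equivariant section of $\Dc(W_u)\to\Dc(W_{g^*})$.

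Evaluation at $[h]$ identifies the line $\Dc(V)/(\Fil^0+D)$ with $\Dc(W_f)/\Dc(W_f)^{\varphi=\alpha(f)}$. Since $f_\alpha$ is noble, $[f^*]$ is a basis of the latter.

\begin{definition}\label{def:reg}
The regulators of $\xi$ are defined by
\[
\log_V(\xi)([h])\equiv R_p\cdot[f^*]\mod \Dc(W_f)^{\varphi=\alpha(f)},\qquad R_\infty=\pr_k\big(h\log|u|^2\big).
\]
\end{definition}

The second formula is Beilinson's regulator integral. By Proposition~\ref{prop:rankin},
\begin{equation}\label{Rinf}
R_\infty=\kappa_0(k)L^\circ(f,g,k).
\end{equation}
This is not zero. Indeed, the primitive $L$-function does not vanish at the edge of the critical strip \cite{Sh}, and by \S\ref{sss:WM} neither do the Euler polynomials by which $L(f,g,s)$ differs from it.

\subsection{Local properties of $\xi$}
The next result shows that $R_p$ is the regulator of an element of the Selmer group, as the conjecture requires. In weight two, results of this kind are due to Scholl \cite{Sc}.

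\begin{proposition}
The class $\xi$ lies in $H^1_f(\Q,V)$.
\end{proposition}

\begin{proof}
It remains to show that $\xi$ is unramified at each prime $\ell\neq p$. Suppose first that $\ep=1$ and $\ell=c$. The Frobenius elements on $W_f$ and $W_{g^*}$ have the same determinant and different traces, so they have no common eigenvalue. Hence $H^0(\Q_c,V^*(1))=0$, and every class in $H^1(\Q_c,V)$ is unramified.

In all other cases $u$ is a product of powers of units over $\Z_\ell$, by \S\ref{sss:unit}. We may replace $\Q_\ell$ by a finite extension $K$. We may also replace $Y$ by a curve of full level divisible by two coprime integers $\geqslant3$; then $W_u$ is still a subquotient of $H(\CV\otimes\CK)$. The Katz--Mazur model of this curve carries an elliptic curve, and its compactification is smooth along the cusps, which are disjoint sections \cite[Theorem~10.9.1]{KM}. After enlarging $K$, choose a semistable modification which is an isomorphism over the smooth locus \cite{Te}. Let $\mathcal Y$ be the complement of the cusps in it.

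The sheaf $\mathcal G=\CV\otimes\CK$ is lisse on $\mathcal Y$ and tame along the cusps. So the vanishing cycles sequence reads
\[
0\to H^1(\mathcal Y_{\overline{\mathbb F}_\ell},\mathcal G)\to H(\mathcal G)\to\bigoplus_{\text{nodes }z}\mathcal G_z(-1).
\]
Inertia acts trivially on the outer terms, and the last term has weights $k$ and $k-2$. Therefore the monodromy operator $\mathsf n$ of $W_u$ satisfies $\mathsf n^2=0$ and kills the part of weight $k-1$.

Choose a linear splitting of $W_u$ compatible with the grading by weights. The off-diagonal block of $\mathsf n$ is then a weight-preserving map $\nu:W_{g^*}\to W_f$. We use the two cases of \S\ref{sss:WM}. If $W_{g^*}$ is unramified over $K$, then $\nu=0$ because $\mathsf n$ kills the weight $k-1$. If only $W_f$ is unramified, then $\nu=0$ because the weights differ. Otherwise identify $W_{g^*}$ and $W_f$ as graded spaces with monodromy. Then $\nu$ is diagonal, and $\mathsf n^2=0$ says that its trace is zero. So $\nu$ is the commutator of the monodromy with a linear map. In each case $W_u$ splits over the inertia group.
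\end{proof}

\section{The improved $p$-adic $L$-function}\label{sec:imp}

\subsection{Overconvergent forms}
\subsubsection{}\label{sss:lambda}
Let $U_p$ and $V_p$ be the usual operators on $q$-expansions. The stabilization of $f_x^*$ with $U_p$-eigenvalue $p^{x-1}/\beta(f_x)=\ep_f(p)^{-1}\mathbf a_p(x)$ varies in a Coleman family $\f^*$. At $x=k$ it is noble. It therefore spans its generalized eigenspace in the overconvergent forms of tame level $N_f$, and it is not in the image of $\theta^{k-1}$; see \cite{Co}, \cite[\S2]{Bel}.

For $U$ small, $\f^*$ thus spans a direct summand of the Hecke module of overconvergent families. Take the normalized trace from tame level $M$ to $N_f$, and then the coefficient of $\f^*$. This gives linear forms $\lambda_x$, analytic in $x\in U$, as in \cite[\S9]{LZ16}. They satisfy
\begin{equation}\label{lambda}
\lambda_x\circ U_p=\ep_f(p)^{-1}\mathbf a_p(x)\,\lambda_x,\qquad
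\lambda_x(G)=\Big(1-\frac{\beta(f_x)}{\alpha(f_x)}\Big)^{-1}\pr_x(G).
\end{equation}
The second formula is for classical $x$ and classical cusp forms $G$ of level $M$; it follows from the first and from $\lambda_x(\f_x^*)=1$. Moreover $\lambda_k\circ\theta^{k-1}=0$.

\subsubsection{}
For forms $G$ and $F$ of weights $l$ and $r$, the Rankin--Cohen bracket is
\[
[G,F]_n=\sum_{i=0}^n(-1)^i\binom{l+n-1}{n-i}\binom{r+n-1}{i}\theta^iG\cdot\theta^{n-i}F .
\]
It is unchanged if $\theta$ is replaced by $\delta$, or by the Gauss--Manin connection. So it preserves holomorphic forms, and also overconvergent families \cite[\S3]{Ur}. On $q$-expansions one checks that
\begin{equation}\label{UV}
U_p[V_pG,F]_n=p^n[G,U_pF]_n,\qquad U_p[G,V_pF]_n=p^n[U_pG,F]_n .
\end{equation}
If $r=0$ and $n\geqslant1$, only derivatives of $F$ occur. In that case $[h,F_0]_n$ means $[h,\log u]_n$, which is a holomorphic cusp form.

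Since $\pr_x$ kills the image of $\delta$, we have $\pr_x(\delta^ih\,\delta^{n-i}F_r)=(-1)^i\pr_x(h\,\delta^nF_r)$. Vandermonde's identity and Proposition~\ref{prop:rankin} then give, for $(r,n)\neq(0,0)$,
\begin{equation}\label{RC}
\pr_x[h,F_r]_n=\binom{x-2}{n}\kappa_n(x)L^\circ(f_x,g,l+n).
\end{equation}

\subsubsection{}
For $r$ near $0$ in $\mathcal W$ consider the ordinary Eisenstein family
\[
\bF_r=\sum_{d,\nu\geqslant1,\ p\nmid\nu}\ep^\flat(d)\nu^{r-1}q^{d\nu}.
\]
It is overconvergent, and $U_p\bF_r=\ep(p)^{-1}\bF_r$. For integers $r\geqslant4$ in its domain we have $\bF_r=(1-p^{r-1}V_p)F_r$. Also $\bF_0=(1-p^{-1}V_p)\log u$.

Let $n\geqslant0$ be an integer with $l+n\in S$. Put $r=x-l-2n$ and $Q(G)=\lambda_x([G,\bF_r]_n)$. By (\ref{lambda}) and (\ref{UV}),
\begin{equation}\label{QV}
Q(V_pG)=\frac{p^n}{\ep_g(p)\mathbf a_p(x)}\,Q(G).
\end{equation}
For the $p$-depletion $h^{[p]}=(1-\alpha(g)V_p)(1-\beta(g)V_p)h$ this gives
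\begin{equation}\label{dep}
Q(h^{[p]})=\Big(1-\frac{p^{l+n-1}}{\mathbf a_p(x)\alpha(g)}\Big)\Big(1-\frac{p^{l+n-1}}{\mathbf a_p(x)\beta(g)}\Big)Q(h).
\end{equation}

\begin{lemma}\label{lem:euler}
Let $x$ be classical and put $\rho=\beta(f_x)/p^{l+n}$. Let $P$ be a linear form on the span of $h$ and $V_ph$ such that $Q=P\circ(1-\rho U_p)$ on this span. Then
\[
Q(h)=\frac{(1-\rho\alpha(g))(1-\rho\beta(g))}{1-\beta(f_x)/(p\alpha(f_x))}\,P(h).
\]
\end{lemma}

\begin{proof}
From $U_ph=b_ph-\alpha(g)\beta(g)V_ph$ we get
\[
(1-\rho U_p)\big(h-\rho\alpha(g)\beta(g)V_ph\big)=(1-\rho\alpha(g))(1-\rho\beta(g))h .
\]
Apply $P$ and use (\ref{QV}).
\end{proof}

\subsection{Factorization}
Suppose that $x$ is classical, and that either $r\geqslant4$, or $r=0$ and $n\geqslant1$. By (\ref{lambda}) and (\ref{UV}), the form $P(G)=\lambda_x([G,F_r]_n)$ satisfies the hypothesis of Lemma~\ref{lem:euler}. Using (\ref{RC}) we obtain
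\begin{equation}\label{Qh}
Q(h)=\binom{x-2}{n}\kappa_n(x)\,\frac{(1-\rho\alpha(g))(1-\rho\beta(g))}{C(f_x)}\,L^\circ(f_x,g,l+n).
\end{equation}

\begin{proposition}\label{prop:fact}
For every integer $n\geqslant0$ with $l+n\in S$, and every $x\in U$,
\[
\binom{x-2}{n}\kappa_n(x)\,L_p(\f,g)(x,l+n)=\lambda_x\big([h^{[p]},\bF_{x-l-2n}]_n\big).
\]
The same identity holds with $g$ replaced by $g_w$ and $l$ by $y(w)$, for any noble $w\in T$, the prime $c$ being kept fixed.
\end{proposition}

\begin{proof}
For large classical $x$ this follows from (\ref{interp}), (\ref{dep}) and (\ref{Qh}). Both sides are analytic in $x$. For large $x$ the argument uses neither (\ref{exc}) nor the inequality defining $c$, so it also applies to $g_w$.
\end{proof}

Since $m\leqslant k-2$, we may shrink $U$ so that $\binom{x-2}{m}$ is a unit on it.

\begin{definition}
The improved $p$-adic $L$-function is
\[
L_p^+(x)=\Big(1-\frac{p^{s_0-1}}{\mathbf a_p(x)\alpha(g)}\Big)\frac{\lambda_x([h,\bF_{x-k}]_m)}{\binom{x-2}{m}\kappa_m(x)}\ \in\CO(U).
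\]
\end{definition}

Proposition~\ref{prop:fact} and (\ref{dep}) give
\begin{equation}\label{improved}
L_p(\f,g)(x,s_0)=\Big(1-\frac{p^{s_0-1}}{\mathbf a_p(x)\beta(g)}\Big)L_p^+(x).
\end{equation}

\subsection{The regulator formula}

\begin{theorem}\label{thm:reg}
One has $L_p^+(k)=L^+$.
\end{theorem}

\begin{proof}
If $k>l$, this is (\ref{Qh}) with $r=0$ and $n=m$. Let $k=l$, so that $Q(G)=\lambda_k(G\bF_0)$ and $\rho=\beta(f)/p^k$. We shall construct from $W_u$ a form $P$ to which Lemma~\ref{lem:euler} applies.

\emph{Step 1: the isocrystal.} The isocrystal of $\CK$ has a basis $e_0,e_1$, in which $e_1$ is the canonical basis of $\Dc(E(1))$, the vector $e_0$ spans $\Fil^0$, and $\nabla e_0=d\log u\cdot e_1$. Restrict it to strict neighbourhoods of the ordinary locus, and use the canonical lift of Frobenius. On $q$-expansions this lift is $V_p$. The horizontal section $e_0-\log u\cdot e_1$ is fixed by Frobenius, so
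\[
\varphi e_1=p^{-1}e_1,\qquad \varphi e_0=e_0-\bF_0\,e_1 .
\]
Let $H^\dagger(-)$ denote the first logarithmic de Rham cohomology of these neighbourhoods. By \cite{Co}, $H^\dagger(\CV)$ is the space of overconvergent forms of weight $k$ modulo the image of $\theta^{k-1}$. It contains $\Dc(H(\CV))$, and
\begin{equation}\label{frob}
\varphi[G]=p^{k-1}[V_pG].
\end{equation}
Put $\mathsf U=p^{k-1}\varphi^{-1}$. This operator is induced by a multiple of the trace of Frobenius, and it acts on $H^\dagger(\CV)$ as $U_p$. On $H^\dagger(\CV\otimes\CK)$ the projection formula gives $\mathsf U[G\,\varphi(e_0)]=[U_p(G)e_0]$. Hence
\begin{equation}\label{Ue0}
\mathsf U[Ge_0]=[U_p(G)e_0]+\mathsf U[G\bF_0\,e_1].
\end{equation}

\emph{Step 2: the push-out.} By \S\ref{sss:lambda}, $\lambda_k$ is a linear form on $H^\dagger(\CV)$. The kernel of $H^\dagger(\CV)e_1\to H^\dagger(\CV\otimes\CK)$ is zero if $k>2$, and is spanned by the Eisenstein class $[d\log u]$ if $k=2$. In either case $\lambda_k$ kills it. Pushing out by $\lambda_k$ and pulling back to $\Dc(W_{g^*})$, we obtain an extension of $\varphi$-modules
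\[
0\to E\to\mathbf H\to\Dc(W_{g^*})\to0 .
\]
By (\ref{lambda}), $\mathsf U$ acts on the line $E$ by $p\cdot p^{k-1}/\beta(f)=\rho^{-1}$.

The restriction of $\lambda_k$ to $\Dc(H(\CV))$ factors through the quotient $\Dc(W_f)$. So $\mathbf H$ is also a push-out of $\Dc(W_u)$. Let $\sigma:\Dc(W_{g^*})\to\mathbf H$ be the $\varphi$-equivariant section. By (\ref{frob}), $[G]$ lies in $\Dc(W_{g^*})$ for every $G$ in the span of $h$ and $V_ph$. For such $G$ put
\[
P(G)=[Ge_0]-\sigma[G]\ \in E.
\]

\emph{Step 3: the two properties of $P$.} Applying $\mathsf U$ and using (\ref{Ue0}), we find
\[
\rho^{-1}P(G)=P(U_pG)+\rho^{-1}Q(G).
\]
This is the hypothesis of Lemma~\ref{lem:euler}. Next, $[he_0]$ is a lift of $[h]$ lying in $\Fil^{k-1}$. So $P(h)=\lambda_k(\log_V(\xi)([h]))$ by \S\ref{sss:faltings}. Since $\lambda_k\circ\varphi=\beta(f)\lambda_k$, the form $\lambda_k$ kills $\Dc(W_f)^{\varphi=\alpha(f)}$. Therefore
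\[
P(h)=R_p\,\lambda_k(f^*)=\big(1-\beta(f)/\alpha(f)\big)^{-1}R_p .
\]
Lemma~\ref{lem:euler} now gives
\[
\lambda_k(h\bF_0)=\frac1{C(f)}\Big(1-\frac{\beta(f)\alpha(g)}{p^k}\Big)\Big(1-\frac{\beta(f)\beta(g)}{p^k}\Big)R_p ,
\]
and the theorem follows from (\ref{Rinf}).
\end{proof}

\section{Beilinson--Flach elements in families}\label{sec:BF}

\subsection{The classes of Loeffler and Zerbes}
Take $U$ and $S$ of the same radius, and so small that the function $\varpi=2s-x-y$ satisfies $|\varpi|\leqslant1$ on $\CX$. We also take $U$ as small as is required in \cite{LZ16}; this condition involves $\f$ only. Let $w\in T$ be noble, let $T'$ be a sufficiently small disc around $w$, and put $\CX'=U\times T'\times S$. We write $\sigma_b$ for the automorphism of a cyclotomic field which raises roots of unity to the power $b$. The following theorem collects the known results that we need.

\begin{theorem}\label{thm:LZ}
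Let $b>1$ be prime to $6Np$, and let $\ell$ be either $1$ or a prime not dividing $6bNp$. There are classes ${}_b\BF_\ell\in H^1(\Q(\mu_\ell),\bW_{\CX'})$ with the following properties.

{\rm i)} The class ${}_b\BF_1$ lies in $\Sel(\CX')$. On $\CX_w$, the function $\Log({}_b\BF_1)$ is a unit times
\[
\big(1-b^{\varpi}\ep(b)^{-1}\big)L_p(\f,g_w).
\]

{\rm ii)} The class $b'^2\big(1-b'^{\varpi}\ep(b')^{-1}\sigma_{b'}^2\big)\,{}_b\BF_\ell$ is symmetric in $b$ and $b'$.

\noindent Now let $\mathbf p\in\CX'$ be a point where $x,y$ are classical and $s$ is an integer. Assume that $H^0(\Q(\mu_{p^\infty}),\bW_{\mathbf p})=0$.

{\rm iii)} There is a stable lattice $\Lambda\subset\bW_{\mathbf p}$, independent of $\ell$, such that ${}_b\BF_\ell(\mathbf p)$ comes from $H^1(\Q(\mu_\ell),\Lambda)$.

{\rm iv)} The corestriction of ${}_b\BF_\ell(\mathbf p)$ to $\Q$ is $c_\ell\cdot{}_b\BF_1(\mathbf p)$. Here $c_\ell$ is integral, and it is congruent modulo $\ell-1$ to a unit times $\det(1-\mathrm{Frob}_\ell\mid\bW_{\mathbf p})$.
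\end{theorem}

\begin{proof}
The classes are those of \cite[Theorem~5.4.2]{LZ16}. Part i) is the explicit reciprocity law \cite[Theorems~7.1.2 and 7.1.5]{LZ16}, \cite{Lo}; it is restated in \cite[\S\S5.2 and 6.1]{BH}. Part ii) is inherited from the corresponding relation between smoothed Siegel units \cite[\S5]{KLZ17}. For iii) see \cite[Proposition~2.4.7 and the proof of Theorem~8.1.4]{LZ16}, and also \cite[\S3.4]{BLLV}. Part iv) is the norm relation of \cite[Proposition~4.3.1]{GGX}.
\end{proof}

\subsection{Removing the smoothing factor}

\begin{lemma}\label{lem:vanish}
Let $\ep=1$ and let $b\nmid6Np$ be a prime. Let $\mathbf p\in\CX'$ be a point where $x>y$ are classical and $s$ is the integer $(x+y)/2$. Then ${}_b\BF_1(\mathbf p)=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a Galois element.} Write $\bW_{\mathbf p}=\mathrm{Hom}(W_1,W_2)$, with $W_1=W_{f_x}$ and $W_2$ irreducible of dimension two. Since $\ep=1$, the two representations have the same determinant on $H=\mathrm{Gal}(\overline\Q/\Q(\mu_{p^\infty}))$. So for $\tau\in H$,
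\[
\det(1-\tau\mid\bW_{\mathbf p})=\frac{(\mathrm{tr}(\tau\mid W_1)-\mathrm{tr}(\tau\mid W_2))^2}{\det(\tau\mid W_1)} .
\]
If the traces agreed on $H$, then $\mathrm{Hom}_H(W_1,W_2)$ would be non-zero, and $W_2$ would be a twist of $W_1$. This is impossible, because the differences of their Hodge--Tate weights are $x-1$ and $y-1$. So we can choose $\tau\in H$ with $d_\tau=\det(1-\tau\mid\bW_{\mathbf p})\neq0$. In particular parts iii) and iv) of Theorem~\ref{thm:LZ} apply.

The extension $\Q(\mu_{p^\infty},b^{1/p^\infty})/\Q(\mu_{p^\infty})$ is totally ramified above $b$, and $\bW_{\mathbf p}$ is unramified at $b$. After multiplying $\tau$ by an element of inertia, we may assume that $\tau$ fixes this field.

\emph{Step 2: an invariant class.} Let $\nu$ be large. By Chebotarev's theorem there is a prime $\ell\nmid 6bNp$ which splits in $\Q(\mu_{p^\nu},b^{1/p^\nu})$ and whose Frobenius acts on $\Lambda/p^\nu$ as $\tau$. Then $\ell\equiv1\bmod p^\nu$, so $c_\ell$ has the same valuation as $d_\tau$.

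Let $K\subset\Q(\mu_\ell)$ be the subfield of degree $p^\nu$. Since $b$ is a $p^\nu$th power modulo $\ell$, the element $\sigma_b$ is trivial on $K$. Put $z={}_b\BF_1(\mathbf p)$, and let $z_K$ be the corestriction of ${}_b\BF_\ell(\mathbf p)$ to $K$. As $\varpi(\mathbf p)=0$, part ii) of Theorem~\ref{thm:LZ} gives $(1-\sigma_{b'}^2)z_K=0$ for all $b'>1$ prime to $6\ell Np$. Since $p$ is odd, the elements $\sigma_{b'}^2$ exhaust $\mathrm{Gal}(K/\Q)$. So $z_K$ is invariant, and part iv) gives
\begin{equation}\label{div}
\mathrm{res}_K(c_\ell z)=p^\nu z_K .
\end{equation}

\emph{Step 3: divisibility.} The field $K$ is totally ramified at $\ell$, so $H^0(K,\bW_{\mathbf p}/\Lambda)=H^0(\Q,\bW_{\mathbf p}/\Lambda)$. This group is finite; let $p^C$ kill it. Then $p^C$ kills the torsion of $H^1(K,\Lambda)$. By inflation--restriction it also kills the kernel of $H^1(\Q,\Lambda/p^\nu)\to H^1(K,\Lambda/p^\nu)$.

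Let $\tilde z\in H^1(\Q,\Lambda)$ be a lift of $z$. By (\ref{div}) and part iii), the class $p^{2C}d_\tau\tilde z$ vanishes in $H^1(\Q,\Lambda/p^\nu)$. Here $C$ and $d_\tau$ do not depend on $\nu$. Hence $p^{2C}d_\tau\tilde z=0$, and $z=0$.
\end{proof}

\begin{theorem}\label{thm:smooth}
For every noble $w\in T$ there is a class $\mathbf z_w\in\Sel(\CX_w)$ such that $\Log(\mathbf z_w)=L_p(\f,g_w)$.
\end{theorem}

\begin{proof}
On $\CX$ we have $b^\varpi\equiv1\bmod p$. If $\ep\ne1$, choose $b$ with $\ep(b)\neq1$. Then the factor in Theorem~\ref{thm:LZ}~i) is a unit, and we are done.

If $\ep=1$, take $b$ prime. The factor is then a unit times $\varpi$. By Lemma~\ref{lem:cx}~i), we may view ${}_b\BF_1$ as an element of the free module $C^1_{\CX'}$. The points $\mathbf p$ of Lemma~\ref{lem:vanish} are Zariski dense in the divisor $\varpi=0$, which is isomorphic to $U\times T'$. Hence ${}_b\BF_1=\varpi\mathbf z$ for some $\mathbf z\in C^1_{\CX'}$. The modules $C^2_{\CX'}$ and $H^1(\bN''_{\CX'})$ are torsion-free, so $\mathbf z$ is a cocycle and lies in $\Sel(\CX')$. Its restriction to $\CX_w$, multiplied by a unit, is the required class.
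\end{proof}

\subsection{The non-noble case}
The conclusion of Theorem~\ref{thm:smooth} persists when $\CX$ is shrunk. So we no longer require $U$ and $S$ to have the same radius.

\begin{proposition}\label{prop:limit}
Assume that $V$ satisfies {\bf C1--5)} and that $D$ is regular. Then, after shrinking $\CX$, there is a class $\mathbf z_0\in\Sel(\CX_0)$ with $\Log(\mathbf z_0)=L_p(\f,g)$, whether or not $g_\alpha$ is noble.
\end{proposition}

\begin{proof}
\emph{Step 1: a generator.} By Proposition~\ref{prop:Linv}~iii) and the Euler characteristic formula, we may assume that $C^2=0$ and that $C^1$ has rank two. Since $H^2(\bN'_o)=0$, the map $H^1(\bN_o)\to H^1(\bN''_o)$ is surjective, and it kills $v\cup\ord$. By Proposition~\ref{prop:Linv}~i), the map $C^1\to H^1(\bN'')$ is then surjective at $o$. We may assume that it is surjective everywhere.

Hence $\Sel(\CX)$ is free of rank one, and a generator $\mathbf y$ restricts to a generator of each $\Sel(\CX_w)$. Put $\Theta=\Log(\mathbf y)$. We must show that $\Theta|_{\CX_0}$ divides $L_p(\f,g)$. By Theorem~\ref{thm:smooth}, $\Theta|_{\CX_w}$ divides $L_p(\f,g_w)$ for all noble $w$.

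Write $\Theta(x,0,s_0)=(1-p^ma)B$ as in Lemma~\ref{lem:local}. The class $\mathbf y(o)$ is non-zero. So that lemma and Proposition~\ref{prop:Linv}~i) give $B(k)\neq0$, and $\Theta(x,0,s_0)$ is not identically zero. By Weierstrass preparation, after shrinking $S$ and $T$, the function $\Theta$ is a unit times a Weierstrass polynomial in $x$.

\emph{Step 2: divisibility on the lines $s=l+n$.} Fix an integer $n\geqslant0$ with $l+n\in S$. Let $\mathbf h$ be $\g(q)$ if $\ep\ne1$, and $\g(q^c)$ if $\ep=1$. On $U\times T$ consider the analytic functions
\[
\Theta_n(x,w)=\binom{x-2}{n}\Theta(x,w,y(w)+n),\qquad
\Psi_n(x,w)=\lambda_x\big([(1-\mathbf b_pV_p)\mathbf h,\ \bF_{x-y-2n}]_n\big).
\]
The quotient $\CO(U\times T)/(\Theta_n)$ is finite and free over $\CO(T)$. By Proposition~\ref{prop:fact} and Step 1, the class of $\Psi_n$ in this quotient vanishes at each noble $w$. There are infinitely many such $w$, so the class is zero.

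Now put $w=0$ and apply Proposition~\ref{prop:fact} to $g$ itself. Since $\kappa_n$ is a unit, we find that $\Theta(x,0,l+n)$ divides $L_p(\f,g)(x,l+n)$ in $\CO(U)$.

\emph{Step 3: conclusion.} The quotient $\CO(\CX_0)/(\Theta)$ is finite and free over $\CO(S)$. By Step 2, the class of $L_p(\f,g)$ in it vanishes at infinitely many points of $S$. So this class is zero.
\end{proof}

\section{Extra zeros of Rankin--Selberg $L$-functions}\label{sec:main}

\subsection{The zeta element}
\begin{proposition}\label{prop:zeta}
Assume that $f_\alpha$ is noble, that $\alpha(g)\ne\beta(g)$ and that {\rm(\ref{exc})} holds. Suppose that $\mathbf z_0\in\Sel(\CX_0)$ satisfies $\Log(\mathbf z_0)=L_p(\f,g)$. Then $L_{p,\alpha}(f,g,s_0)=0$, and a constant multiple $Z$ of $\mathbf z_0(o)$ has image
\[
v\cup\big(L'_{p,\alpha}(f,g,s_0)\cdot\ord+L^+\cdot\log\chi\big)\quad\text{in }H^1(\bD^*(\chi)).
\]
\end{proposition}

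\begin{proof}
The vanishing follows from (\ref{improved}). Apply Lemma~\ref{lem:local} to the localization of $\mathbf z_0$, with $A=\CO(U)$, $x_0=k$ and $j=s-l$. By (\ref{pma}) and (\ref{improved}), the function $B$ of that lemma is $L_p^+$. By Theorem~\ref{thm:reg}, $B(k)=L^+$.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem II]
The point $w=0$ is noble, so Theorem~\ref{thm:smooth} provides the class $\mathbf z_0$ needed in Proposition~\ref{prop:zeta}. The resulting class $Z$ is unramified outside $p$ by \S\ref{sss:WM}.
\end{proof}

\begin{proof}[Proof of Theorem I]
We first check the standing assumptions of Sections \ref{sec:tri}--\ref{sec:BF}. Since $\CE(V,D)=0$, condition {\bf C2)} shows that $p^{-1}$ is an eigenvalue of $\varphi$ on $D$. We label the roots for $g$ so that (\ref{exc}) holds.

By weak admissibility, $\varphi$ is not scalar on $\Dc(W_f)$ or on $\Dc(W_g)$. If either form had a double root, $\varphi$ would therefore have a non-trivial Jordan block for each of its eigenvalues on $\Dc(V)$. This contradicts {\bf C3)}. So both forms have distinct roots, and $e=1$.

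The line $\Fil^{k-1}\Dc(W_f)\otimes\Fil^{l-1}\Dc(W_g)$ lies in $\Fil^0\Dc(V)$, because $k+l-2\geqslant s_0$. If $f_\alpha$ were not noble, this line would also lie in $D$, and $D$ would not be regular. So $f_\alpha$ is noble, and $L_{p,\alpha}(f,g,s)$ is defined.

Propositions \ref{prop:limit} and \ref{prop:zeta} now show that $L_{p,\alpha}(f,g,s_0)=0$. They also give a global class with local coordinates $L'_{p,\alpha}(f,g,s_0)$ and $L^+$. By Proposition~\ref{prop:Linv}~ii),
\[
L'_{p,\alpha}(f,g,s_0)=\CL(V,D)\,L^+ .\qedhere
\]
\end{proof}

\begin{thebibliography}{Ben14a}
\bibitem[Bei]{Bei} A. Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).
\bibitem[Bel]{Bel} J. Bella\"iche, \emph{Critical $p$-adic $L$-functions}, Invent. Math. 189 (2012).
\bibitem[Ben11]{Ben11} D. Benois, \emph{A generalization of Greenberg's $\mathcal L$-invariant}, Amer. J. Math. 133 (2011).
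\bibitem[Ben14]{Ben14} D. Benois, \emph{On extra zeros of $p$-adic $L$-functions: the crystalline case}, in: Iwasawa Theory 2012, Springer, 2014.
\bibitem[Ben14a]{Ben14a} D. Benois, \emph{Trivial zeros of $p$-adic $L$-functions at near-central points}, J. Inst. Math. Jussieu 13 (2014).
\bibitem[BH]{BH} D. Benois and S. Horte, \emph{On extra zeros of $p$-adic Rankin--Selberg $L$-functions}, arXiv:2009.01096.
\bibitem[BDR]{BDR} M. Bertolini, H. Darmon and V. Rotger, \emph{Beilinson--Flach elements and Euler systems I}, J. Algebraic Geom. 24 (2015).
\bibitem[Bes]{Bes} A. Besser, \emph{On the syntomic regulator for $K_1$ of a surface}, Israel J. Math. 190 (2012).
\bibitem[BLLV]{BLLV} K. B\"uy\"ukboduk, A. Lei, D. Loeffler and G. Venkat, \emph{Iwasawa theory for Rankin--Selberg products of $p$-non-ordinary eigenforms}, Algebra Number Theory 13 (2019).
\bibitem[BLV]{BLV} K. B\"uy\"ukboduk, A. Lei and G. Venkat, \emph{Iwasawa theory for symmetric squares of non-$p$-ordinary eigenforms}, arXiv:1807.11517.
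\bibitem[Co]{Co} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).
\bibitem[Fa]{Fa} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois representations}, in: Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.
\bibitem[GGX]{GGX} A. Graham, D. Gulotta and Y. Xu, \emph{Bounding Selmer groups for the Rankin--Selberg convolution of Coleman families}, arXiv:1905.08002.
\bibitem[Hi]{Hi} H. Hida, \emph{A $p$-adic measure attached to the zeta functions associated with two elliptic modular forms II}, Ann. Inst. Fourier 38 (1988).
\bibitem[HKM]{HKM} T.-H. Huang, A. Kazi and L. Marannino, \emph{New perspectives on $p$-adic regulator formulae}, arXiv:2601.05406.
\bibitem[KM]{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton Univ. Press, 1985.
\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
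\bibitem[KLZ17]{KLZ17} G. Kings, D. Loeffler and S. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).
\bibitem[KLZ20]{KLZ20} G. Kings, D. Loeffler and S. Zerbes, \emph{Rankin--Eisenstein classes for modular forms}, Amer. J. Math. 142 (2020).
\bibitem[KL]{KL} D. Kubert and S. Lang, \emph{Modular units}, Springer, 1981.
\bibitem[Lo]{Lo} D. Loeffler, \emph{A note on $p$-adic Rankin--Selberg $L$-functions}, Canad. Math. Bull. 61 (2018).
\bibitem[LZ16]{LZ16} D. Loeffler and S. Zerbes, \emph{Rankin--Eisenstein classes in Coleman families}, Res. Math. Sci. 3 (2016).
\bibitem[LZ19]{LZ19} D. Loeffler and S. Zerbes, \emph{Iwasawa theory for the symmetric square of a modular form}, J. reine angew. Math. 752 (2019); arXiv:1512.03678.
\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
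\bibitem[Ol]{Ol} M. Olsson, \emph{On Faltings' method of almost \'etale extensions}, in: Algebraic Geometry, Seattle 2005, Amer. Math. Soc., 2009.
\bibitem[Po]{Po} J. Pottharst, \emph{Analytic families of finite-slope Selmer groups}, Algebra Number Theory 7 (2013).
\bibitem[RR]{RR} \'O. Rivero and V. Rotger, \emph{Derived Beilinson--Flach elements and the arithmetic of the adjoint of a modular form}, J. Eur. Math. Soc. 23 (2021).
\bibitem[Sc]{Sc} A. Scholl, \emph{Integral elements in $K$-theory and products of modular curves}, in: The Arithmetic and Geometry of Algebraic Cycles, Kluwer, 2000; part II, arXiv:0710.5453.
\bibitem[Sh]{Sh} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).
\bibitem[Te]{Te} M. Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. 19 (2010).
\bibitem[Ur]{Ur} E. Urban, \emph{Nearly overconvergent modular forms}, in: Iwasawa Theory 2012, Springer, 2014.
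\end{thebibliography}

\end{document}
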